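\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{On the critical modulus of continuity for weak solutions of one-dimensional isentropic gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that continuous weak solutions of the one-dimensional isentropic Euler equations are not unique, and we locate the regularity at which uniqueness is restored. For every convex pressure law the threshold is the modulus of continuity $\exp(-\sqrt{\kappa\log(1/r)\log\log(1/r)})$ with $\kappa=1/2$. For $\kappa<1/2$, every classical solution shares its initial data with a continuum of weak solutions having this modulus, and energy need not be conserved. For $\kappa>1/2$, a Riccati inequality on strips around characteristics shows that weak solutions are locally Lipschitz and unique.
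\end{abstract}
{\bf MSC Classification 2010:} 35L65, 35A02, 76N15

\section{Introduction}
This paper concerns the $p$-system
\begin{equation}\label{Eq_p}
v_t-u_x=0,\qquad u_t+p(v)_x=0,
\end{equation}
which governs the one-dimensional isentropic motion of a gas. Here $t$ is time, $x$ is the Lagrangian mass coordinate, $v$ is the specific volume and $u$ is the velocity. The pressure $p$ is a smooth function on an open interval $\mathcal J$ with $p'<0<p''$, for instance $p(v)=v^{-\gamma}$, $\gamma\ge1$, on $(0,\infty)$. System \eqref{Eq_p} is the basic example of a pair of conservation laws
\begin{equation}\label{Eq_sys}
U_t+f(U)_x=0,\qquad f\in C^\infty(\mathcal V;\R^2),\quad \mathcal V\subset\R^2 \text{ open},
\end{equation}
that is strictly hyperbolic and genuinely nonlinear. This means that $Df$ has real eigenvalues $\lambda_1<\lambda_2$, with right eigenvectors $r_i$ such that $\nabla\lambda_i\cdot r_i\neq0$. We always assume these two properties.

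Smooth data generate a classical solution, whose gradient in general blows up in finite time \cite{Lax}. Afterwards one works with weak solutions. They are not unique, and the classical selection criteria of Lax and Liu test their jumps, see \cite{DafBook}. Such criteria say nothing about solutions of the following kind.

\begin{definition}[Continuous weak solutions]
A \emph{continuous weak solution} of \eqref{Eq_sys} on an open set or on a closed strip in $\R^2$ is a continuous $\mathcal V$-valued function that satisfies \eqref{Eq_sys} in the sense of distributions in the interior.
\end{definition}

For a scalar law, Dafermos \cite{DafCont} proved that continuous weak solutions are constant along characteristics and produce no entropy; see \cite{ABC} for extensions. Chen, Vasseur and Yu \cite{CVY} discovered that uniqueness of continuous solutions can fail for systems. Their theorem requires the genuine nonlinearity to be small compared with the curvature of the rarefaction curves. This forces the vectors $D^2f(r_1,r_1)$ and $D^2f(r_2,r_2)$ to be independent, and so excludes \eqref{Eq_p}, for which they are parallel. Convex integration has also produced discontinuous solutions of one-dimensional systems \cite{Krupa1,Krupa2} and continuous solutions of the isentropic Euler equations in several dimensions \cite{GK,MQ}. In the opposite direction, entropy is conserved above the Onsager exponent $1/3$ \cite{GMS}, and Cheng, Faile and Krupa \cite{CFK} showed that the nonuniqueness of \cite{CVY} cannot extend to $C^\alpha$ with $\alpha>1/2$. To our knowledge these results leave two questions open:
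\emph{Is a continuous weak solution of \eqref{Eq_p} determined by its initial data? If it is not, which modulus of continuity separates uniqueness from nonuniqueness?}

Our point of departure is the study by Jamr\'oz \cite{GJ} of arbitrary weak solutions of the Camassa-Holm equation, which builds on \cite{DafCont,DafHS}. No admissibility is assumed there. The solution is examined on thin strips bounded by characteristics, where a Riccati law controls one sign of the slope in one direction of time, and time reversal controls the other sign. This restricts the ways in which energy can be created and annihilated. For Camassa-Holm the forcing along characteristics is bounded. For a system, the forcing of one wave family by the other obeys no such bound, so we apply the argument one scale at a time. The outcome is a limit on how fast oscillations can decay from one scale to the next. We then construct solutions that asymptotically attain this limit.

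The following example and the comments after it are only a heuristic guide to the proofs.

\begin{example}[Holding a front]
In a frame moving with the speed of sound, a weak wave $w$ of one family obeys, to leading order,
\[
w_t+(w^2+\tau)_x=0,
\]
where the stress $\tau\ge0$ is the mean square of all finer oscillations. If $\tau=0$, a periodic wave of amplitude $a$ and wavelength $\ell$ breaks after a time of order $\ell/a$. If $\tau=a^2-w^2$, it is stationary. When $w$ is close to a square wave, this stress is concentrated in thin ridges around the zeros of $w$, but its height is still $a^2$.
\end{example}

Three observations lead to the threshold.
\begin{itemize}
\item A ridge can be supplied by waves of the other family, created on one side of the front and annihilated on the other. Their wavelength must be at most about $a\ell$.
\item The ridge can be shared among about $\log(1/a)$ wavelengths, each carrying amplitude $a/\sqrt{\log(1/a)}$.
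\item These waves have fronts of their own, which must be held in turn.
\end{itemize}
Iterating the map $(\ell,a)\mapsto(a\ell,a/\sqrt{\log(1/a)})$ gives $\log^2(1/a)\sim\frac12\log(1/\ell)\log\log(1/\ell)$. Our goal is to prove that this count is correct, including the constant $\frac12$.

Section \ref{Sec_main} contains the statements. In Section \ref{Sec_char} we derive the Riccati inequality, and in Section \ref{Sec_rigid} we use it to prove uniqueness above the threshold. Section \ref{Sec_flex} is devoted to the construction, from which nonuniqueness below the threshold is deduced in Section \ref{Sec_concl}.

\section{Main results}\label{Sec_main}
\begin{definition}[The scale of moduli]
For $\kappa>0$ and $0<r\le e^{-e}$ let
\[
\omega_\kappa(r):=\exp\Big(-\sqrt{\kappa\,\log(1/r)\,\log\log(1/r)}\Big),
\]
and extend $\omega_\kappa$ by a constant to larger $r$. The class $C^{\omega_\kappa}$ consists of the bounded functions $U$ for which there is $C$ such that $|U(P)-U(P')|\le C\omega_\kappa(|P-P'|)$ for all points $P,P'$ of the domain.
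\end{definition}

These classes shrink as $\kappa$ grows, and each contains all H\"older classes. Note also that $\int_0^1\omega_\kappa(r)\,dr/r<\infty$.

\begin{theorem}[Nonuniqueness below the threshold]\label{Th_non}
Let $\kappa<1/2$. Let $(v,u)$ be a bounded Lipschitz solution of \eqref{Eq_p} on $[0,T]\times\R$, with $v$ in a compact subset of $\mathcal J$. For all $0<t_1<t_2<T$ and $\epsilon>0$ there is a continuum of distinct weak solutions $(\tilde v,\tilde u)\in C^{\omega_\kappa}([0,T]\times\R)$ such that
\begin{itemize}
\item $(\tilde v,\tilde u)=(v,u)$ for $t\notin(t_1,t_2)$,
\item $|\tilde v-v|+|\tilde u-u|\le\epsilon$ everywhere.
\end{itemize}
If $(v,u)$ is $1$-periodic in $x$, they can be chosen $1$-periodic. If $(v,u)$ is constant, the periodic solutions so obtained do not conserve the total energy.
\end{theorem}

\begin{theorem}[Uniqueness above the threshold]\label{Th_rigid}
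Let $\kappa>1/2$ and consider any system \eqref{Eq_sys}.
\begin{enumerate}[i)]
\item A weak solution on an open set that belongs locally to $C^{\omega_\kappa}$ is locally Lipschitz. In particular, it satisfies every entropy equality.
\item Two weak solutions in $C^{\omega_\kappa}([0,T]\times\R)$ that take values in a compact subset of $\mathcal V$ and agree at $t=0$ are equal.
\end{enumerate}
\end{theorem}

Thus $\kappa=1/2$ is critical for \eqref{Eq_p}, both for uniqueness and for conservation of energy, whatever the pressure law. It plays the role that the exponent $1/3$ plays for energy conservation in incompressible flow \cite{CET,Isett}. Below the threshold, shocks can be avoided altogether.

\begin{theorem}[Global continuous solutions]\label{Th_global}
Let $\kappa<1/2$ and $\bar v\in\mathcal J$. There is $\epsilon>0$ with the following property. Every pair $(v_0,u_0)\in C^3(\R)$ with bounded derivatives and $|v_0-\bar v|+|u_0|\le\epsilon$ is the initial datum of a weak solution of \eqref{Eq_p} in $C^{\omega_\kappa}([0,\infty)\times\R)$.
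\end{theorem}

Theorems \ref{Th_non} and \ref{Th_global} follow from our main technical result, which says that any small nonnegative stress can be absorbed.

\begin{theorem}[Absorption of stress]\label{Th_abs}
Let $\kappa<1/2$ and let $J_0\subset\mathcal J$ be a compact interval. There is $\delta_*>0$ such that for $0<\delta\le\delta_*$ and all Lipschitz functions $v:\R^2\to J_0$ and $\tau:\R^2\to[0,\delta]$ there is $\psi\in C^2(\R^2)$ with
\begin{equation}\label{Eq_abs}
\psi_{tt}+p(v+\psi_{xx})=p(v)+\tau,\qquad D^2\psi\in C^{\omega_\kappa},\qquad |D^2\psi|\le\delta^{1/3}.
\end{equation}
The function $\psi$ and its derivatives up to order two vanish on $\{\tau=0\}$. If $v$ and $\tau$ are $1$-periodic in $x$, so is $\psi$.
\end{theorem}

\begin{remark}
For $v$ bounded away from zero, the particle position $\mathsf x$, defined by $\mathsf x_x=v$ and $\mathsf x_t=u$, gives a bi-Lipschitz $C^1$ change of variables. It transforms continuous weak solutions of \eqref{Eq_p} into those of the isentropic Euler equations in Eulerian form (compare \cite{Wagner}) and preserves $C^{\omega_\kappa}$. The threshold is therefore the same in Eulerian coordinates, away from vacuum.
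\end{remark}

\begin{remark}
We do not decide the endpoint $\kappa=1/2$. The new solutions in Theorem \ref{Th_non} have no jumps, but they violate the local energy inequality, as they must by weak-strong uniqueness \cite[Chapter 5]{DafBook}. Theorem \ref{Th_non} does not hold for every system \eqref{Eq_sys}: two uncoupled Burgers equations are a counterexample.
\end{remark}

\section{Preliminaries on characteristics}\label{Sec_char}
Every state in $\mathcal V$ is the centre of a closed ball $B\subset\mathcal V$ near which there are Riemann coordinates $(w_1,w_2)$. These are smooth functions that form a bi-Lipschitz chart and satisfy $\nabla w_i\,Df=\lambda_i\nabla w_i$ and $\partial\lambda_i/\partial w_i>0$. Fix such a ball. In this section constants depend only on $f$ and $B$.

We treat one family at a time. Write $w=w_i$ and $\lambda=\lambda_i$, and let $z$ and $\lambda^*$ be the other coordinate and the other speed. Following Lax \cite{Lax}, choose a smooth function $h\ge1$ on $B$ such that
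\[
(\lambda-\lambda^*)h_z+\lambda_zh=0.
\]
Let $V$ be a Lipschitz $B$-valued solution of
\begin{equation}\label{Eq_R}
V_t+f(V)_x=\mathcal R_x,
\end{equation}
where $\mathcal R$ is continuous, and Lipschitz in $x$. With all functions of the state evaluated at $V$, the chain rule gives, almost everywhere,
\begin{equation}\label{Eq_wh}
w_t+\lambda w_x=\nabla w\cdot\mathcal R_x,\qquad h_t+(\lambda h)_x=h\lambda_ww_x+\nabla h\cdot\mathcal R_x.
\end{equation}
We shall average the slope $w_x$ against the even kernel of unit mass
\[
K_r(s):=\frac{3}{2r^3}(r-|s|)_+^2 .
\]

\begin{lemma}[Riccati inequality on a strip]\label{Lem_Ric}
There are $c_0,C>0$ with the following property. Let $V$ solve \eqref{Eq_R} with $|V_x|\le L$ and $|\mathcal R|\le b^2$. Let $\dot\xi=\lambda(V(t,\xi))$ on $[t_1,t_2]$, let $0<r\le c_0/L$, and suppose that $V$ is defined near the strip $|x-\xi(t)|\le r$. Put
\[
\sigma(t,x):=\int_{\xi(t)}^xh\,dy,\qquad q(t):=\int K_r(\sigma)\,w_x\,dx .
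\]
Then $q$ is Lipschitz and $\dot q\le-c_0q^2+Cb^2/r^2$ almost everywhere. Moreover, for $t_1<t<t_2$,
\begin{equation}\label{Eq_two}
-C\Big(\frac br+\frac1{t_2-t}\Big)\le q(t)\le C\Big(\frac br+\frac1{t-t_1}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Write $K=K_r$. Since $h\ge1$, the set $\{|\sigma|\le r\}$ lies in the strip. By \eqref{Eq_wh},
\[
\sigma_t+\lambda\sigma_x=\Gamma+e,\qquad \Gamma:=\int_\xi^xh\lambda_ww_y\,dy,\qquad e:=\int_\xi^x\nabla h\cdot\mathcal R_y\,dy .
\]
Integration by parts gives $|e|\le Cb^2(1+Lr)\le Cb^2$ in the strip.

For Lipschitz functions $\varphi,w$, with $\varphi$ compactly supported in $x$, one has $\frac d{dt}\int\varphi w_x\,dx=\int(\varphi_tw_x-\varphi_xw_t)\,dx$, as is seen by mollifying $w$. Taking $\varphi=K(\sigma)$, we obtain
\[
\dot q=\int K'(\sigma)\Gamma w_x\,dx+\int K'(\sigma)e\,w_x\,dx-\int K'(\sigma)h\nabla w\cdot\mathcal R_x\,dx .
\]
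As $|K'|\le3/r^2$ and $Lr\le c_0$, the second integral is at most $Cb^2/r^2$ in absolute value. So is the third, because $x\mapsto K'(\sigma)h\nabla w$ has total variation at most $C/r^2$.

In the first integral write $w_x=g\Gamma_x$ with $g=1/(h\lambda_w)$, and integrate by parts on each side of $\xi$. No boundary terms appear, since $\Gamma=0$ at $\xi$, where $K'(\sigma)$ jumps, and $K'(\pm r)=0$. For $0<|\sigma|<r$ we have $K''=3/r^3$, and $|g_x|\le CL$. Hence, if $c_0$ is small,
\[
\int K'(\sigma)g\Gamma\Gamma_x\,dx=-\frac12\int_{|\sigma|<r}\Big(\frac{3}{r^3\lambda_w}+K'(\sigma)g_x\Big)\Gamma^2dx\le-\frac c{r^3}\int_{|\sigma|<r}\Gamma^2dx
\]
with $c>0$. On the other hand,
\[
|q|=\Big|\int(K(\sigma)g)_x\Gamma\,dx\Big|\le\frac C{r^2}\int_{|\sigma|<r}|\Gamma|\,dx,\qquad\text{so}\qquad q^2\le\frac C{r^3}\int_{|\sigma|<r}\Gamma^2dx .
\]
This proves the differential inequality, after decreasing $c_0$.

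If $q(t)<-C'b/r$ with $C'$ large, then $q$ decreases on $[t,t_2]$ and satisfies $\dot q\le-c_0q^2/2$ there. Since $q$ stays finite, $|q(t)|\le2/(c_0(t_2-t))$. This is the lower bound in \eqref{Eq_two}. The upper bound follows by time reversal, because $-q(-t)$ satisfies the same differential inequality.
\end{proof}

\begin{remark}\label{Rem_W}
At a fixed time, use $s=\int^xh\,dy$ as the space variable and let $W(s)$ be $w$ expressed in it. Then $q$ is the value of $(K_r*W)'$ at the point corresponding to $\xi(t)$.
\end{remark}

Let $Q(P,R)$ be the open square with centre $P$ and half-side $R$. For $P=(t,x)$ define the mean oscillation of $U$ by
\[
\Theta(P,\ell)^2:=\min_{c\in\R^2}\frac1{2\ell}\int_{x-\ell}^{x+\ell}|U(t,y)-c|^2dy .
\]

\begin{proposition}[Comparison of two scales]\label{Prop_scale}
There are $C_1\ge1$ and $b_0>0$ with the following property. Let $0<b\le b_0$ and $0<\ell\le T$, and let $U$ be a $B$-valued continuous weak solution on $Q(P_0,2C_1T)$. If $\Theta(P,b\ell)\le b$ for all $P\in Q(P_0,C_1T)$, then
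\[
\Theta(P_0,\ell)\le C_1\Big(b\sqrt{\log(1/b)}+\frac\ell T\Big).
\]
\end{proposition}

\begin{proof}
By scaling and translation, assume $\ell=1$ and $P_0=0$. Let $\eta_b$ be a standard mollifier in $x$, supported in $[-b,b]$. Put $V=\eta_b*U$ and $\mathcal R=f(V)-\eta_b*f(U)$, as in \cite{CET}. Then \eqref{Eq_R} holds on $Q(0,C_1T)$. The hypothesis and Taylor's formula give
\begin{equation}\label{Eq_moll}
|V_x|+|V_t|\le C,\qquad|\mathcal R|\le Cb^2,\qquad\int_{-1}^1|U-V|^2(0,x)\,dx\le Cb^2 .
\end{equation}

Take $W$ as in Remark \ref{Rem_W} at time $0$, and let $J$ be the interval of $s$ that corresponds to $|x|\le1$. Its length lies between $2$ and $2\max h$. If $C_1$ is large, Lemma \ref{Lem_Ric} applies on $[-T,T]$ to the characteristic through any point whose coordinate $s$ is within distance $2$ of $J$. Let $F$ be a primitive of $W$ and put $F_r=K_r*F$. For some constant $r_0\in(0,1]$ we obtain
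\[
|F_r''|\le C(b/r+1/T)\qquad\text{within distance $2$ of $J$, for }0<r\le r_0 .
\]
The kernels are even and convolutions commute. Therefore, on $J$,
\[
|F_r-F_{r/2}|\le|F_r-K_{r/2}*F_r|+|F_{r/2}-K_r*F_{r/2}|\le C(br+r^2/T).
\]
Summing over $r,r/2,r/4,\dots$ gives the same bound for $|F-F_r|$. Comparing $F$ with $F_{\min(r,r_0)}$, we conclude that
\[
|F(s+r)-2F(s)+F(s-r)|\le C(br+r^2/T)\qquad\text{whenever }s\pm r\in J .
\]
In other words, the means of $W$ over the two halves of any subinterval of $J$ of length $2r$ differ by at most $C(b+r/T)$.

We now use the dyadic martingale of $W$, as is customary for Zygmund functions \cite{Makarov}. Let $W_k$ be obtained by averaging $W$ over each of $2^k$ equal parts of $J$. The increments $W_{k+1}-W_k$ are orthogonal in $L^2(J)$ and are bounded by $C(b+2^{-k}/T)$. For $k=\lceil\log_2(1/b)\rceil$ we have $|W-W_k|\le Cb$ by \eqref{Eq_moll}. Hence
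\[
\int_J|W-W_0|^2ds\le C\big(b^2\log(1/b)+T^{-2}\big).
\]
This holds for both families. Since $ds$ is comparable to $dx$ and the Riemann coordinates are bi-Lipschitz, the variance of $V(0,\cdot)$ on $[-1,1]$ obeys the same bound. The last estimate in \eqref{Eq_moll} finishes the proof.
\end{proof}

Both sides of the threshold rest on one elementary fact.

\begin{lemma}\label{Lem_seq}
Suppose that $D_k\to\infty$ and $D_{k+1}-D_k\sim g\log D_k$, where $g>0$. Then $S_k:=\sum_{i\le k}D_i$ satisfies $S_{k+1}\sim S_k$ and $D_k^2\sim g\,S_k\log S_k$.
\end{lemma}
\begin{proof}
The increments of $D_k/\log D_k$ tend to $g$. Hence $D_k\sim gk\log k$, $S_k\sim\frac g2k^2\log k$ and $\log S_k\sim2\log k$.
\end{proof}

\section{Proof of Theorem \ref{Th_rigid}}\label{Sec_rigid}
\noindent{\bf Lipschitz regularity}

The claim is local. We may therefore assume that $U\in C^{\omega_\kappa}$ on $Q(P_*,2R)$, with values in a ball $B$ as above. Decrease $b_0$ so that $\Upsilon(b):=2C_1b\sqrt{\log(1/b)}$ is increasing on $(0,b_0]$ and satisfies $2b\le\Upsilon(b)\le1/2$ there. We claim that
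\begin{equation}\label{Eq_camp}
\Theta(P,\ell)\le4C_1^2\,\ell/R\qquad\text{for }P\in Q(P_*,R),\quad 4C_1^2\,\ell/R\le\Upsilon(b_0).
\end{equation}
Suppose that this fails at $(P_0,\ell_0)$. Put $a_0=4C_1^2\ell_0/R$ and
\[
a_{k+1}=\Upsilon^{-1}(a_k),\qquad\ell_{k+1}=a_{k+1}\ell_k,\qquad T_k=2C_1\ell_k/a_k .
\]
Then $T_{k+1}=a_kT_k\le T_k/2$ and $2C_1T_0=R$. If $\Theta(P_k,\ell_k)>a_k$, then Proposition \ref{Prop_scale} with $b=a_{k+1}$ and $T=T_k$ yields a point $P_{k+1}\in Q(P_k,C_1T_k)$ at which $\Theta(P_{k+1},\ell_{k+1})>a_{k+1}$. The step can be repeated indefinitely inside $Q(P_*,2R)$, because $\sum_{i<k}C_1T_i+2C_1T_k\le R$. Thus $a_k\le C\omega_\kappa(\ell_k)$ for all $k$.

The numbers $D_k=\log(1/a_k)$ satisfy $D_{k+1}-D_k=\frac12\log D_{k+1}+\log(2C_1)$, and $\log(1/\ell_k)\sim S_k$. By Lemma \ref{Lem_seq},
\[
\log^2(1/a_k)\sim\tfrac12\log(1/\ell_k)\log\log(1/\ell_k).
\]
This is incompatible with $\kappa>1/2$, and \eqref{Eq_camp} follows.

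By \eqref{Eq_camp}, $|(\eta_\ell*U)_x|\le C/R$ on $Q(P_*,R)$ for all small $\ell$. Hence $U_x$ is bounded there, and by the equation so is $U_t$. The entropy equalities follow from the chain rule. This proves i).

\medskip
\noindent{\bf Uniqueness}

Let $U,\tilde U$ be as in ii). The data need not be Lipschitz, so a further argument is needed. It suffices to prove that $U=\tilde U$ for a short time, since we can then restart from the last time of agreement. Let
\[
\mathcal A(V,\tilde V):=\int_0^1Df(\tilde V+s(V-\tilde V))\,ds .
\]
Take the balls $B$ so small that, on $B\times B$, the matrix $\mathcal A$ has real eigenvalues $\hat\lambda_1<\hat\lambda_2$ with smooth left eigenvectors $\hat l_1,\hat l_2$. We also require that the range of $\hat\lambda_i$ be disjoint from $\lambda_j(B)$ for $j\ne i$. By compactness and uniform continuity there is $R>0$ such that, for every $x_0$, both solutions map $[0,R]\times[x_0-R,x_0+R]$ into one of finitely many such balls. The constants below may depend on $R$, but not on $x_0$.

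By i), both solutions are locally Lipschitz for $t>0$. Apply Lemma \ref{Lem_Ric} with $\mathcal R=0$ on $[t/2,t+R']$, where $R'$ is a small multiple of $R$. The constants in \eqref{Eq_two} do not depend on $L$, so we may let $r\to0$. For both solutions and $j=1,2$ we obtain
\begin{equation}\label{Eq_one}
-C\le\partial_xw_j\le C/t\qquad\text{for }0<t\le R'\text{ and almost all }|x-x_0|\le R/2 .
\end{equation}

Let $T'$ be small and $t\le T'$. By Peano's theorem there is a curve $\gamma$ on $[0,t]$ with $\gamma(t)=x_0$ and $\dot\gamma=\hat\lambda_i(U,\tilde U)$. Since $w_j(U)$ is constant along the $j$-characteristics of $U$, we have
\[
w_j(s+\epsilon,\gamma(s+\epsilon))=w_j\big(s,\gamma(s)+(\dot\gamma-\lambda_j)\epsilon+o(\epsilon)\big).
\]
By \eqref{Eq_one}, the derivative of $w_j(U)$ along $\gamma$ is therefore equal, for almost every $s$, to $\dot\gamma-\lambda_j(U)$ times a number in $[-C,C/s]$. There are two cases.
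\begin{itemize}
\item If $j=i$, then $|\dot\gamma-\lambda_i(U)|\le C|U-\tilde U|\le C\omega_\kappa(s)$. The total variation of $w_i(U)$ along $\gamma$ is at most $C\int_0^{T'}\omega_\kappa(s)\,ds/s$.
\item If $j\neq i$, then $\dot\gamma-\lambda_j(U)$ has a fixed sign, so the derivative is bounded on one side. The total variation is at most $C(T'+\omega_\kappa(T'))$.
\end{itemize}
The same holds for $\tilde U$. Hence the total variation of $\hat l_i(U,\tilde U)$ along $\gamma$ tends to $0$ with $T'$, uniformly in $x_0$.

Finally, let $\Phi(t,x)=-\int_0^t(f(U)-f(\tilde U))(s,x)\,ds$. Then $\Phi_x=U-\tilde U$, so $\Phi$ is a bounded $C^1$ solution of $\Phi_t+\mathcal A(U,\tilde U)\Phi_x=0$ that vanishes at $t=0$. Along $\gamma$ we have $\hat l_i\cdot d\Phi=0$, that is, $d(\hat l_i\cdot\Phi)=d\hat l_i\cdot\Phi$. Using both values of $i$, we get $\sup|\Phi|\le\frac12\sup|\Phi|$ on $[0,T']\times\R$ if $T'$ is small. Thus $\Phi=0$ and $U=\tilde U$ there. \qed

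\section{Proof of Theorem \ref{Th_abs}}\label{Sec_flex}
The proof is an iteration of the type used in \cite{DLS,CVY}. The new element is the profile added at each stage. It has $m$ levels of square waves from alternating families, and each level holds the fronts of the preceding one. We proceed in the following order:
\begin{itemize}
\item square waves and ridges,
\item removal of one ridge,
\item the profile with $m$ levels,
\item one stage of the iteration,
\item passage to the limit.
\end{itemize}
Fix an integer $m\ge3$ and let $n$ be a large integer. Constants, including those in $O(\cdot)$, may depend on $m$ but never on $n$. We call a family of smooth functions \emph{tame} if, for every $k\ge0$, their derivatives of order $k$ are bounded by $n^{C_kn}$, with $C_k$ independent of $n$ and of the member of the family.

\medskip
\noindent{\bf Square waves and ridges}

Put
\[
M=n^{m+2},\qquad d_k=M^{1-2k},\qquad\ell_k=M^{-2k},
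\]
so that $\ell_k/d_k=d_k/\ell_{k-1}=1/M$. Fix a smooth even function $0\le\zeta\le1$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. The \emph{ridge profile} is
\[
\rho(s):=\frac1n\sum_{k=1}^n\zeta(s/d_k)^2 .
\]
It equals $1$ near $0$ and vanishes for $|s|\ge1/M$. The \emph{square wave} $A$ is defined by $A(y+1)=-A(y)$ and
\[
A(y):=\operatorname{sgn}(y)\,\big(1-\rho(ny)\big)\Big(\frac{1+1/M}{1-\rho(ny)+1/M}\Big)^{1/2},\qquad|y|\le\tfrac12 .
\]
This function is tame, $|A|\le1$, and
\begin{equation}\label{Eq_A}
A=(-1)^i\ \text{ on }\Big[i+\frac1n,\,i+1-\frac1n\Big],\qquad A(y)^2+\sum_{i\in\Z}\rho(n(y-i))=1+O(1/M).
\end{equation}
Let $G$ satisfy $G''=A$ and $G(y+1)=-G(y)$. Then $|G|,|G'|\le1$.

\begin{definition}[Ridge sums]
Let $z\in[0,1]\times\R^{j-1}$ be a parameter whose first coordinate is called $\alpha$. A \emph{ridge sum in the variable $s\in\R$} is a function
\[
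\tau(z,s)=\sum_\nu a_\nu(z)^2\,\rho\Big(\frac{s-s_\nu(z)}{e_\nu}\Big)
\]
such that
\begin{itemize}
\item the widths $e_\nu\in[n^{-Cn},1]$ are constants,
\item the amplitudes $a_\nu\ge0$ are tame and vanish for $\alpha=0$,
\item the centres $s_\nu$ are smooth, and $\nabla s_\nu$ obeys tame bounds on $\supp a_\nu$,
\item the sets $Z_\nu:=\{(z,s):z\in\supp a_\nu,\ |s-s_\nu(z)|\le e_\nu\}$ are pairwise disjoint and form a locally finite family.
\end{itemize}
Its \emph{height} is $\sup_{\nu,z}a_\nu(z)^2$, which is an upper bound for $\tau$.
\end{definition}

\noindent{\bf Removal of one ridge}

The next lemma trades one ridge for a family of transversal ridges that are lower by a factor of order $n$.

\begin{lemma}\label{Lem_ridge}
There are a tame function $\hat H(\alpha,s,y)$ on $[0,1]\times\R^2$ and a ridge sum $\hat\tau$ in the variable $y$, with parameter $(\alpha,s)$, such that
\[
\hat H_{sy}+\hat H_{yy}^2=\alpha^2\rho(s)-\hat\tau+O(n^{-m}).
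\]
The amplitudes of $\hat\tau$ are at most $C\alpha n^{-1/2}$. These amplitudes and $\hat H$ vanish for $\alpha=0$ and for $|s|\ge1$.
\end{lemma}

\begin{proof}
Each of the $n$ terms of $\rho$ will be produced by its own square wave, placed on the plateaus of all coarser waves.

\emph{The intervals.} For an interval $I$, let $I^\circ$ be what remains after removing a fraction $4/n$ of its length at each end. Let $0\le\chi_I\le1$ be a smooth cutoff that equals $1$ on $I^\circ$, vanishes outside $I$ and within $3|I|/n$ of its endpoints, and satisfies $|\chi_I^{(k)}|\le C_k(n/|I|)^k$. We take all $\chi_I$ to be affine copies of one function.

Let $\mathcal I_0=\{[i,i+1]:i\in\Z\}$. For $1\le k\le n$, let $\mathcal I_k$ consist of the intervals $[i\ell_k,(i+1)\ell_k]$ that lie in $I^\circ$ for some $I\in\mathcal I_{k-1}$, called their parent. Since $n$ divides $M$, they tile $I^\circ$. The function $\chi_k:=\sum_{I\in\mathcal I_{k-1}}\chi_I$ is $1$-periodic, and
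\[
\theta_k:=\int_0^1\chi_k^2\,dy\ge(1-8/n)^k\ge e^{-9}.
\]
Put $b_k=(n\theta_k)^{-1/2}\le Cn^{-1/2}$. Define $W_I=0$ for $I\in\mathcal I_0$. For $I=[i\ell_k,(i+1)\ell_k]\in\mathcal I_k$ with parent $I'$, define $W_I=W_{I'}+(-1)^ib_k$. Thus $|W_I|\le C\sqrt n$.

\emph{The waves.} For $1\le k\le n$ and $I\in\mathcal I_{k-1}$ let
\[
\phi_I=\frac{y-2\alpha W_Is}{\ell_k},\qquad H_I=\alpha b_k\zeta(s/d_k)\chi_I(y)\,\ell_k^2\,G(\phi_I),\qquad w_I=\alpha b_k\zeta(s/d_k)\chi_I(y)A(\phi_I).
\]
Since $\ell_k/d_k=1/M$ and $\ell_k|\chi_I'|\le Cn/M^2$, differentiation gives
\begin{equation}\label{Eq_HI}
\partial_y^2H_I=w_I+O(1/M),\qquad\partial_s\partial_yH_I=-2\alpha W_Iw_I+O(1/M).
\end{equation}
At each point at most one interval of each generation contributes.

Let $I=I_{k-1}\subset I_{k-2}\subset\dots\subset I_0$ be the chain of ancestors of $I$. Suppose that
\begin{equation}\label{Eq_zone}
|s|\le d_k,\qquad y\in I,\qquad\operatorname{dist}(y,\partial I)\ge2\ell_{k-1}/n .
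\end{equation}
Let $1\le l\le k-1$ and write $I_l=[i\ell_l,(i+1)\ell_l]$. Then $\zeta(s/d_l)=1$ and $\chi_{I_{l-1}}(y)=1$. Moreover, $y$ is at distance at least $2\ell_l/n$ from $\partial I_l$, whereas
\[
|2\alpha W_{I_{l-1}}s|\le C\sqrt n\,d_{l+1}=C\sqrt n\,\ell_l/M<\ell_l/n .
\]
Consequently,
\begin{equation}\label{Eq_plat}
\phi_{I_{l-1}}\in\Big(i+\frac1n,\,i+1-\frac1n\Big),\qquad w_{I_{l-1}}=(-1)^i\alpha b_l .
\end{equation}
Condition \eqref{Eq_zone} holds on the support of $w_I$. There the coarser waves therefore add up to exactly $\alpha W_I$, and so
\begin{equation}\label{Eq_sq}
\Big(\sum_Iw_I\Big)^2=\sum_Iw_I^2+2\alpha\sum_IW_Iw_I .
\end{equation}

\emph{The new ridges.} For $I\in\mathcal I_{k-1}$ and $i\in\Z$ put
\[
y_{I,i}=i\ell_k+2\alpha W_Is,\qquad a_{I,i}=\alpha b_k\zeta(s/d_k)\chi_I(y_{I,i}),\qquad\hat\tau=\sum_{I,i}a_{I,i}^2\,\rho\Big(\frac{y-y_{I,i}}{\ell_k/n}\Big).
\]
On the set $Z_{I,i}$ we have both \eqref{Eq_zone} and $|\phi_I-i|\le1/n$. These sets are clearly disjoint for the same $I$ and different $i$, and for intervals that are not nested. For nested intervals they are disjoint by \eqref{Eq_plat}. Hence $\hat\tau$ is a ridge sum, and its amplitudes have the stated properties.

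On $Z_{I,i}$ we have $|\chi_I(y)-\chi_I(y_{I,i})|\le C/M^2$. Together with \eqref{Eq_A} and $\sum_kb_k^2\le C$, this gives
\begin{equation}\label{Eq_w2}
\sum_Iw_I^2=\alpha^2\sum_{k=1}^nb_k^2\,\zeta(s/d_k)^2\chi_k(y)^2-\hat\tau+O(1/M).
\end{equation}

\emph{The corrector.} It remains to replace $\chi_k^2$ by its mean $\theta_k$. The functions $\Pi(s)=\int_0^s\zeta^2$ and $X_k(y)=\int_0^y(\chi_k^2-\theta_k)$ are bounded by $1$. Let
\[
H^c=-\alpha^2\zeta(s)\sum_{k=1}^nb_k^2\,d_k\,\Pi(s/d_k)X_k(y).
\]
Since $d_k\le1/M$ and $d_k|\chi_k'|\le Cn/M$, we have
\begin{equation}\label{Eq_Hc}
H^c_{sy}=-\alpha^2\sum_{k=1}^nb_k^2\,\zeta(s/d_k)^2(\chi_k^2-\theta_k)+O(1/M),\qquad H^c_{yy}=O(n/M).
\end{equation}
The function $\hat H=H^c+\sum_IH_I$ is tame, because $1/\ell_n=n^{2(m+2)n}$. It vanishes for $\alpha=0$ and for $|s|\ge1$. By \eqref{Eq_HI} and \eqref{Eq_Hc}, $\hat H_{yy}=\sum_Iw_I+O(n/M)$, and $|\sum_Iw_I|\le C\sqrt n$. Combining \eqref{Eq_HI}, \eqref{Eq_sq}, \eqref{Eq_w2} and \eqref{Eq_Hc}, we get
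\[
\hat H_{sy}+\hat H_{yy}^2=\alpha^2\sum_{k=1}^nb_k^2\theta_k\,\zeta(s/d_k)^2-\hat\tau+O(n^2/M).
\]
This is the claim, since $b_k^2\theta_k=1/n$ and $n^2/M=n^{-m}$.
\end{proof}

\noindent{\bf The profile with $m$ levels}

Below, $\partial_j$ denotes differentiation in $y_j$.

\begin{proposition}\label{Prop_prof}
There are tame functions $H_j(\alpha,y_1,\dots,y_j)$ on $[0,1]\times\R^j$, $1\le j\le m$, that vanish for $\alpha=0$ and satisfy
\begin{equation}\label{Eq_prof}
\sum_{j=2}^m\partial_{j-1}\partial_jH_j+\Big(\sum_{j=1}^m\partial_j^2H_j\Big)^2=\alpha^2+O(n^{1-m}).
\end{equation}
\end{proposition}

\begin{proof}
Write $\mathcal W_j=\sum_{i\le j}\partial_i^2H_i$ and $\mathcal E_j=\sum_{2\le i\le j}\partial_{i-1}\partial_iH_i+\mathcal W_j^2$. We construct the functions inductively so that
\[
\mathcal E_j=\alpha^2-\tau_j+O(n^{-m}),
\]
where $\tau_j$ is a ridge sum in $y_j$ of height at most $(C/n)^{j-1}$. The case $j=m$ gives \eqref{Eq_prof}. For $j=1$ take $H_1=\alpha G(y_1)$ and $\tau_1=\alpha^2\sum_i\rho(n(y_1-i))$, and use \eqref{Eq_A}.

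For the inductive step write $z=(\alpha,y_1,\dots,y_{j-1})$, $s=y_j$ and $y=y_{j+1}$. Let $a_\nu,s_\nu,e_\nu$ be the data of $\tau_j$. Note that $a_\nu\le1$ for large $n$. Put
\[
Y_\nu(z,s)=2\int_{s_\nu(z)}^s\mathcal W_j(z,s')\,ds',\qquad\Psi_\nu=\Big(a_\nu(z),\ \frac{s-s_\nu(z)}{e_\nu},\ \frac{y-Y_\nu(z,s)}{e_\nu}\Big),
\]
and define
\[
H_{j+1}=\sum_\nu e_\nu^2\,\hat H\circ\Psi_\nu,\qquad\tau_{j+1}=\sum_\nu\hat\tau\circ\Psi_\nu .
\]
The $\nu$-th terms vanish unless $(z,s)\in Z_\nu$, and these sets are disjoint. On $Z_\nu$ the integral $Y_\nu$ is taken over an interval of length at most $1$, so $Y_\nu$ obeys tame bounds there. Hence $H_{j+1}$ is tame, and it vanishes for $\alpha=0$.

Let $\hat a_\mu,\hat y_\mu,\hat e_\mu$ be the data of $\hat\tau$. Then $\tau_{j+1}$ is a ridge sum in $y$ with amplitudes $\hat a_\mu$, centres $Y_\nu+e_\nu\hat y_\mu$ and widths $e_\nu\hat e_\mu$, where $\hat a_\mu$ and $\hat y_\mu$ are evaluated at the first two components of $\Psi_\nu$. Disjointness for different $\nu$ is inherited from $\tau_j$, and for equal $\nu$ from $\hat\tau$. The height is at most $C/n$ times that of $\tau_j$.

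Finally, on $Z_\nu$ we have $\partial_y^2H_{j+1}=\hat H_{yy}\circ\Psi_\nu$ and $\partial_s\partial_yH_{j+1}=\hat H_{sy}\circ\Psi_\nu-2\mathcal W_j\,\hat H_{yy}\circ\Psi_\nu$. The cross term in $\mathcal W_{j+1}^2$ therefore cancels, and Lemma \ref{Lem_ridge} gives
\[
\mathcal E_{j+1}-\mathcal E_j=(\hat H_{sy}+\hat H_{yy}^2)\circ\Psi_\nu=\tau_j-\tau_{j+1}+O(n^{-m}).
\]
Outside the sets $Z_\nu$, the functions $\mathcal E_{j+1}-\mathcal E_j$, $\tau_j$ and $\tau_{j+1}$ all vanish.
\end{proof}

\noindent{\bf One stage of the iteration}

From now on, constants may also depend on $p$ and on a compact interval $J_1\subset\mathcal J$.

\begin{proposition}\label{Prop_stage}
The following holds for all sufficiently small $\delta>0$ and all $\Lambda\ge1$. Let $v:\R^2\to J_1$ and $\tau:\R^2\to\R$ satisfy
\begin{equation}\label{Eq_ind}
0\le\tau\le\delta,\qquad\Lip v\le\delta^{1/2}\Lambda,\qquad\Lip\tau\le\delta\Lambda .
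\end{equation}
Put $\delta'=\delta\,(\log(1/\delta))^{2-m}$ and $\Lambda'=\delta^{-(m+1)/2}\Lambda$. Then there is a smooth function $\psi$, vanishing near $\{\tau=0\}$, with
\[
\|\psi\|_{C^2}\le\delta^{1/2-1/m},\qquad|D^3\psi|\le\Lambda',
\]
such that $v':=v+\psi_{xx}$ and $\tau':=\tau-\psi_{tt}-p(v')+p(v)$ satisfy \eqref{Eq_ind} with $\delta',\Lambda'$ in place of $\delta,\Lambda$. If $v,\tau$ are $1$-periodic in $x$, so is $\psi$.
\end{proposition}

\begin{proof}
\emph{Parameters.} Let $D=\log(1/\delta)$, $n=\lfloor D/(\log D)^2\rfloor$ and $E=\delta^{-1/(20m)}$. Then $n\log n=o(D)$. For small $\delta$, the functions $H_j$ of Proposition \ref{Prop_prof} and their derivatives up to order three are therefore bounded by $E$. Moreover,
\[
\delta^{3/2}E^3\le\delta/E\le\delta n^{1-m}=o(\delta')\qquad(\delta\to0).
\]
Choose $\ell$ so that $1/\ell$ is an even integer in $[E^2\Lambda,3E^2\Lambda]$, and put
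\[
\ell'=\frac\ell E,\qquad N=\frac{E^2}{\delta^{1/2}\ell'},\qquad\Omega=N\delta^{(1-m)/2}\le3E^5\delta^{-m/2}\Lambda .
\]

\emph{Cells.} We first move the stress into disjoint cells by a corrector that oscillates in time, a device familiar from \cite{CL,GR}. Let $0\le\varphi\le1$ be smooth, even and supported in $(-1,1)$, with $\sum_{l\in\Z}\varphi(\cdot-l)^2=1$. The function $\varphi(T)^2-4\varphi(4T)^2$ is even and has integral zero. It is thus equal to $\Xi''$ for some smooth $\Xi$ supported in $(-1,1)$.

The cells $Q$ have centres $P_Q=(t_Q,x_Q)=((l+i/2)\ell',\,i\ell)$, where $i,l\in\Z$. With $T=(t-t_Q)/\ell'$ and $X=(x-x_Q)/\ell$, the cell is $Q=\{|T|\le1,|X|\le1\}$. The functions $\varphi(T)^2\varphi(X)^2$ form a partition of unity with bounded overlap. Since neighbouring columns are staggered, the functions $\varphi(4T)\varphi(X)$ have pairwise disjoint supports. On $Q$,
\begin{equation}\label{Eq_osc}
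|v-v(P_Q)|\le C\delta^{1/2}/E^2,\qquad|\tau-\tau(P_Q)|\le C\delta/E^2 .
\end{equation}
Put
\[
\tau_Q=(\tau(P_Q)-\delta'/2)_+,\qquad\alpha_Q=(\tau_Q/\delta)^{1/2}\varphi(4T)\varphi(X)\in[0,1],\qquad\psi^0=\sum_Q\tau_Q\,\ell'^2\,\Xi(T)\varphi(X)^2 .
\]
Then $|D^2\psi^0|\le C\delta$, $|D^3\psi^0|\le C\delta\Omega$, and
\begin{equation}\label{Eq_psi0}
\psi^0_{tt}=\sum_Q\tau_Q\varphi(T)^2\varphi(X)^2-4\delta\sum_Q\alpha_Q^2,\qquad\psi^0_{xx}=O(\delta/E^2).
\end{equation}

\emph{Waves.} Fix $Q$. Let $c=(-p'(v(P_Q)))^{1/2}$, $\beta=p''(v(P_Q))/2$ and $\varepsilon=2(\beta\delta)^{1/2}/c^2$, so that $\varepsilon$ is comparable to $\delta^{1/2}$. Define
\[
N_j=(-4/\varepsilon)^{j-1}N,\qquad y_j=N_j\big(x-x_Q+(-1)^jc\,(t-t_Q)\big),
\]
\[
\phi_Q=\sum_{j=1}^m\frac\varepsilon{N_j^2}\,H_j(\alpha_Q,y_1,\dots,y_j),\qquad\psi_Q=\frac{c^2}\beta\,\phi_Q .
\]
The function $\psi_Q$ is smooth and supported in $\supp\alpha_Q$.

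Let $\Box=c^{-2}\partial_t^2-\partial_x^2$. With $\alpha_Q$ held fixed, $\Box$ acts on functions of the phases as $-4\sum N_iN_{i'}\partial_i\partial_{i'}$, where the sum runs over pairs $i<i'$ of opposite parity. In the $j$-th term of $\phi_Q$, the pair $(j-1,j)$ contributes $\varepsilon^2\partial_{j-1}\partial_jH_j$, and all other pairs contribute $O(\delta^2E)$. Terms in which a derivative falls on $\alpha_Q$ are $O(\varepsilon E/(N\ell'))=O(\delta/E)$. Hence
\[
\Box\phi_Q=\varepsilon^2\sum_{j=2}^m\partial_{j-1}\partial_jH_j+O(\delta/E),\qquad\partial_x^2\phi_Q=\varepsilon\sum_{j=1}^m\partial_j^2H_j+O(\delta E).
\]
Since $c^4\varepsilon^2/\beta=4\delta$, equation \eqref{Eq_prof} yields
\begin{equation}\label{Eq_cell}
\partial_t^2\psi_Q-c^2\partial_x^2\psi_Q+\beta(\partial_x^2\psi_Q)^2=\frac{c^4}\beta\big(\Box\phi_Q+(\partial_x^2\phi_Q)^2\big)=4\delta\alpha_Q^2+O(\delta n^{1-m}).
\end{equation}
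One more derivative of any term in these expansions costs at most a factor $C\Omega$. Thus
\begin{equation}\label{Eq_der}
\|\psi_Q\|_{C^2}\le C\delta^{1/2}E,\qquad|D^3\psi_Q|\le C\delta^{1/2}E\Omega,\qquad|\nabla\Box\psi_Q|\le C\delta E\Omega .
\end{equation}

\emph{The new stress.} Let $\psi=\psi^0+\sum_Q\psi_Q$. The lattice of centres is invariant under $x\mapsto x+1$, so periodicity is preserved. By Taylor's formula, \eqref{Eq_osc} and \eqref{Eq_der}, on $\supp\alpha_Q$ we have
\[
p(v+\partial_x^2\psi_Q)-p(v)=-c^2\partial_x^2\psi_Q+\beta(\partial_x^2\psi_Q)^2+O(\delta/E).
\]
Adding $\psi^0_{xx}$ to the argument of $p$ changes its value by $O(\delta/E^2)$. The supports of the $\psi_Q$ are disjoint, so \eqref{Eq_psi0}, \eqref{Eq_cell} and \eqref{Eq_osc} give, everywhere,
\[
\tau'=\tau-\sum_Q\tau_Q\varphi(T)^2\varphi(X)^2+O(\delta n^{1-m})=\min(\tau,\delta'/2)+O(\delta n^{1-m}).
\]
For small $\delta$ the error is at most $\delta'/8$. Hence $0\le\tau'\le\delta'$ wherever $\tau\ge\delta'/4$. At a point where $\tau<\delta'/4$, \eqref{Eq_osc} shows that $\tau_Q=0$ for every cell containing it. Then $\psi$ vanishes near that point and $\tau'=\tau$ there.

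It remains to bound the derivatives. Almost everywhere,
\[
\nabla\tau'=\nabla\tau-\big(\nabla\psi_{tt}+p'(v')\nabla\psi_{xx}\big)-\big(p'(v')-p'(v)\big)\nabla v .
\]
On $\supp\alpha_Q$ we have $p'(v')=-c^2+O(\delta^{1/2}E)$, and outside these sets $\psi=\psi^0$. By \eqref{Eq_der} and the bounds on $\psi^0$,
\[
|\nabla\tau'|\le C\delta E^2\Omega,\qquad|\nabla v'|+|D^3\psi|\le C\delta^{1/2}E\Omega,\qquad\|\psi\|_{C^2}\le C\delta^{1/2}E .
\]
For small $\delta$ we have $\delta'\ge\delta/E$, $CE^3\Omega\le\Lambda'$ and $CE\le\delta^{-1/m}$. All the required bounds follow.
\end{proof}

\noindent{\bf Passage to the limit}

\begin{proof}[Proof of Theorem \ref{Th_abs}]
Since $\kappa<1/2$, we can fix $m\ge7$ such that
\begin{equation}\label{Eq_m}
\kappa_m:=\Big(\frac12-\frac1m\Big)^2\,\frac{2(m-2)}{m+1}>\kappa .
\end{equation}
Let $J_1\subset\mathcal J$ be a compact interval containing $J_0$ in its interior. Start from $v_0=v$, $\tau_0=\tau$, $\delta_0=\delta$ and some $\Lambda_0$ for which \eqref{Eq_ind} holds, and apply Proposition \ref{Prop_stage} repeatedly. Denote by $\psi_k$ the function that leads from $(v_k,\tau_k,\delta_k,\Lambda_k)$ to the next quadruple. If $\delta_*$ is small, then
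\[
\sum_{i\ge k}\delta_i^{1/2-1/m}\le2\delta_k^{1/2-1/m}\le\delta_k^{1/3}.
\]
Hence all $v_k$ take values in $J_1$, and $\psi=\sum_k\psi_k$ converges in $C^2$, with $|D^2\psi|\le\delta^{1/3}$. Telescoping gives
\[
\partial_t^2\sum_{i<k}\psi_i+p(v_k)+\tau_k=p(v)+\tau ,
\]
and letting $k\to\infty$ we obtain the equation in \eqref{Eq_abs}. By induction, every $\tau_k$ vanishes on $\{\tau=0\}$ and every $\psi_k$ vanishes near this set. Periodicity is preserved at each stage.

To find the modulus of continuity, put $r_k=\delta_k/\Lambda_k$, and let $r=|P-P'|\in(r_{k+1},r_k]$. Then
\[
|D^2\psi(P)-D^2\psi(P')|\le r\sum_{i<k}\Lambda_{i+1}+2\sum_{i\ge k}\delta_i^{1/2-1/m}\le C\delta_k^{1/2-1/m}.
\]
The numbers $D_k=\log(1/\delta_k)$ satisfy $D_{k+1}-D_k=(m-2)\log D_k$. Moreover, $\log(1/r)\sim\log\Lambda_k\sim\frac{m+1}2S_k$ as $r\to0$. By Lemma \ref{Lem_seq},
\[
\Big(\frac12-\frac1m\Big)^2D_k^2\sim\kappa_m\log(1/r)\log\log(1/r).
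\]
In view of \eqref{Eq_m}, $\delta_k^{1/2-1/m}\le\omega_\kappa(r)$ for small $r$. Thus $D^2\psi\in C^{\omega_\kappa}$.
\end{proof}

\section{Proofs of Theorems \ref{Th_non} and \ref{Th_global}}\label{Sec_concl}
Both proofs use the following observation. Suppose that, on a strip,
\begin{equation}\label{Eq_sub}
v_t-u_x=0,\qquad u_t+(p(v)+\tau)_x=0,
\end{equation}
and that $\psi$ satisfies \eqref{Eq_abs}. Then $(\tilde v,\tilde u):=(v+\psi_{xx},u+\psi_{xt})$ is a weak solution of \eqref{Eq_p}. Indeed, $\tilde v_t=\tilde u_x$, and
\[
\tilde u_t+p(\tilde v)_x=u_t+(\psi_{tt}+p(\tilde v))_x=u_t+(p(v)+\tau)_x=0 .
\]
This solution coincides with $(v,u)$ wherever $\tau=0$.

\begin{proof}[Proof of Theorem \ref{Th_non}]
Extend $v$ to $\R^2$ so that it is independent of $t$ for $t\le0$ and for $t\ge T$. Take a nonzero smooth function $0\le\vartheta(t)\le1$ supported in $(t_1,t_2)$, and let $\tau=\delta\vartheta(t)$. Since $\tau_x=0$, equations \eqref{Eq_sub} hold. For every small $\delta>0$, Theorem \ref{Th_abs} gives a weak solution with the two listed properties, which is periodic if $(v,u)$ is. Integrating \eqref{Eq_abs} in time, we get
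\[
\int_{t_1}^{t_2}\big(p(\tilde v)-p(v)\big)(t,x)\,dt=\delta\int_{t_1}^{t_2}\vartheta\,dt .
\]
Different values of $\delta$ therefore give different solutions, none of them equal to $(v,u)$.

The energy of a periodic solution is $\int_0^1(\tilde u^2/2+e(\tilde v))\,dx$, where $e'=-p$, so that $e$ is strictly convex. The means of $\tilde v$ and $\tilde u$ are conserved. If $(v,u)$ is constant, Jensen's inequality shows that the energy exceeds its initial value at every time at which $(\tilde v,\tilde u)$ differs from $(v,u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th_global}]
Let $\bar c^2=-p'(\bar v)$, and let $(v^1,u^1)$ solve the linear system $v_t=u_x$, $u_t=\bar c^2v_x$ with data $(v_0,u_0)$. Then $|v^1-\bar v|+|u^1|\le C\epsilon$. The function
\[
g:=p(v_0)-p(\bar v)+\bar c^2(v_0-\bar v)
\]
has three bounded derivatives and satisfies $|g|\le C\epsilon^2$. Choose $k\in C_c^\infty(\R)$ with $k(0)=k'(0)=0$ and $k''(0)=1$. Replacing $k(t)$ by $\mu^2k(t/\mu)$ with $\mu$ small, we may assume that $|k|\sup|g''|\le\epsilon^2$, while $|k''|$ remains bounded by an absolute constant. Put
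\[
v=v^1-k(t)g''(x),\qquad u=u^1-k'(t)g'(x),\qquad\tau^0=p(\bar v)-p(v)-\bar c^2(v^1-\bar v)+k''(t)g(x).
\]
These functions are bounded and Lipschitz, and they satisfy \eqref{Eq_sub}. At $t=0$ we have $(v,u)=(v_0,u_0)$ and $\tau^0=0$. Moreover, $|\tau^0|\le C\epsilon^2$. Define
\[
\tau=\tau^0+\min\big(t\Lip\tau^0,\ \sup|\tau^0|\big)\quad\text{for }t\ge0,\qquad\tau=0\quad\text{for }t<0 .
\]
Then $\tau$ is Lipschitz and $0\le\tau\le C\epsilon^2$. Equations \eqref{Eq_sub} still hold for $t>0$, because the added term does not depend on $x$. For small $\epsilon$, Theorem \ref{Th_abs} applies and gives a global weak solution in $C^{\omega_\kappa}$. It attains the data because $\tau$ vanishes at $t=0$.
\end{proof}

\end{document}
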